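\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf s}

\title[Diffusion under repeated scattering on resonances]{Diffusion of the adiabatic invariant under repeated scattering on resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H_0(I,\eps t)+\eps H_1(I,\theta,\eps t)$ be a smooth Hamiltonian, periodic in the angle and in the slow time. Suppose that the frequency $\partial_IH_0$ changes sign during each slow period and that capture into resonance is impossible. Every resonance crossing then changes the action $I$ by a phase-dependent jump of order $\sqrt\eps$. Under explicit nondegeneracy conditions, we prove that for every absolutely continuous initial distribution the process $I(s/\eps^2)$ converges to a diffusion. Its generator is $\frac12\partial_I(\sigma^2\partial_I)$, where $\sigma^2$ is the sum of the mean square jumps over a period. This justifies the kinetic equation for scattering on resonances. The equations of motion contain no randomness.
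\end{abstract}

\maketitle

\section{Introduction}

We study a Hamiltonian system that crosses the same resonances in every slow period. Each crossing gives the action a small kick. The question is whether these kicks add up like independent random variables for as long as it takes them to destroy the adiabatic invariant.

\subsection{Setting and results}

Let $\T=\R/\mathbb Z$ and consider
\begin{equation}\label{e:ode}
\dot I=-\eps\,\partial_\theta H_1(I,\theta,\tau),\qquad
\dot\theta=\omega(I,\tau)+\eps\,\partial_IH_1(I,\theta,\tau),\qquad \tau=\eps t,
\end{equation}
where $\omega=\partial_IH_0$. The functions $H_0(I,\tau)$ and $H_1$ are $C^\infty$ and $1$-periodic in $\theta$ and $\tau$. We allow $H_1$ to depend smoothly on $\eps$, in which case the hypotheses refer to $\eps=0$. They are imposed for all $I$ in an interval $[I_-,I_+]$.

\smallskip
\noindent\textbf{(H1) No capture.} The function $\omega(I,\cdot)$ has $k\ge2$ zeros per period. They are smooth functions $\tau_j(I)<\tau_{j+1}(I)$ with $\tau_{j+k}=\tau_j+1$, and $\partial_\tau\omega-\partial_I\omega\,\partial_\theta H_1\ne0$ at $\tau=\tau_j(I)$ for every $\theta$.
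\smallskip

It follows that $\omega_j(I)=\partial_\tau\omega(I,\tau_j(I))$ does not vanish and that $1+\tau_j'\partial_\theta H_1>0$ at the resonance. Hence the relation
\[
h_j\big(I,\ \theta+\tau_j'(I)H_1(I,\theta,\tau_j(I))\big)=H_1(I,\theta,\tau_j(I))
\]
defines a smooth function $h_j(I,\vartheta)=\sum_l \hat h_{j,l}(I)e^{2\pi il\vartheta}$. The \emph{jump} at the $j$-th resonance and the \emph{phase advance} after it are
\[
\Delta_j(I,\xi)=-\int_{-\infty}^{\infty}\partial_\vartheta h_j\big(I,\xi+\tfrac12\omega_ju^2\big)\,du,
\qquad
\Theta_j(I)=\int_{\tau_j(I)}^{\tau_{j+1}(I)}\omega(I,\tau)\,d\tau .
\]
The first integral is an improper one, of Fresnel type.

\smallskip
\noindent\textbf{(H2) Twist.} We have $\Theta_j'\neq0$, and at every point the ratio $\Theta_j'/\Theta_{j-1}'$ has a nonzero derivative of some positive order.

\smallskip
\noindent\textbf{(H3) Morse jumps.} All critical points of $\xi\mapsto\Delta_j(I,\xi)$ are nondegenerate.
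\smallskip

Define
\begin{equation}\label{e:sigma}
\sigma^2(I)=\sum_{j=1}^k\int_\T\Delta_j^2\,d\xi=\sum_{j=1}^k\frac{4\pi^2}{|\omega_j|}\sum_{l\in\mathbb Z}|l|\,|\hat h_{j,l}|^2,
\qquad \cA u=\tfrac12(\sigma^2u')'.
\end{equation}
By (H3), $\sigma^2>0$.

\begin{thm}[Diffusion limit]\label{t:main}
Assume (H1)--(H3). Let $(I(0),\theta(0))$ have a fixed absolutely continuous law on $(I_-,I_+)\times\T$, and let $t_\eps$ be the first time at which $I(t)$ reaches $I_-$ or $I_+$. Then for every $T>0$ the process
\[
s\longmapsto I\big(\min(s/\eps^2,\,t_\eps)\big)
\]
converges in law in $C[0,T]$, as $\eps\to0$, to the diffusion with generator $\cA$ started from the law of $I(0)$ and stopped at $I_\pm$.
\end{thm}

\begin{cor}[Lifetime and kinetic equation]\label{c:kinetic}
The variable $\eps^2t_\eps$ converges in law to the exit time of this diffusion. For $s>0$, the law of $I(s/\eps^2)$ on the event $\{\eps^2t_\eps>s\}$ converges weakly to $\varrho(s,I)\,dI$, where
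\[
\partial_s\varrho=\tfrac12\partial_I(\sigma^2\partial_I\varrho),\qquad \varrho(s,I_\pm)=0,
\]
and $\varrho(0,\cdot)$ is the density of $I(0)$.
\end{cor}

\begin{rem}
For analytic $H_0$, the second part of (H2) only says that the ratios are not constant. We make no claim about the passage of $I$ through values at which one of the hypotheses fails.
\end{rem}

\subsection{Relation to previous works}

The jump at a single crossing was found by Chirikov \cite{Ch} and studied systematically by Neishtadt; see \cite{N} and \cite[Chapter 6]{AKN}. This theory predicts that repeated scattering produces a diffusion of the action over $\eps^{-1}$ crossings. The prediction is widely used, for instance for charged particles in waves \cite{Art}. It rests on treating the phases at different crossings as independent.

Dolgopyat \cite{Dol} proved a limit theorem on the shorter scale of $\eps^{-1/2}$ crossings. His limit consists of a drift and of jumps, both produced by resonances that can capture. Under (H1) the action does not move on that scale.

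Blumenthal, De Simoi and Zhang \cite{BdSZ} approached the diffusive scale through a model with constant coefficients, the standard map with kicks of size $\delta$ and twist $\delta^{-1-\alpha}$. They proved a central limit theorem at time $\delta^{-2}$ for $\alpha>8$. They also pointed out that scattering on resonances corresponds to $\alpha=1$, which their method does not reach. With $\alpha=1$ and $\delta=\sqrt\eps$, their estimates cover $o(\eps^{-1/8})$ crossings. Theorem~\ref{t:main} covers the full $\eps^{-1}$ crossings in this scaling, and it does so for the differential equations themselves. (Their model is not a special case of ours, since its twist ratio is constant.)

We know of no earlier diffusion limit for \eqref{e:ode}. The stochastic description of motion along resonances in \cite{GKMR} concerns initial measures carried by an invariant lamination. Positivity of the metric entropy of the standard map, obtained in the recent preprints \cite{OAI,Sl}, does not describe transport and is not used here.

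Dolgopyat, Fayad and Okunev \cite{DFO} study a long random composition of surface maps that is repeated periodically. They name resonance crossings as a motivation but prove nothing about them. We use one of their ideas: a long orbit is hyperbolic as soon as its overlapping short windows are, and area preservation reduces this to a bound for one window. Our argument also has a parallel in their work, where a hyperbolic block acts as a reset: it forgets its input, so that an object which depends on the whole history can be exchanged for an independent one.

In our problem there are no random parameters to exclude, and the period contains only $k$ maps. The window bound must therefore be proved directly, with a sufficiently large exponent. We also have to identify a drift that is much smaller than the individual kicks.

Several other tools are borrowed. The coding of orbits comes from the anti-integrable limit \cite{AA}, and the description of hyperbolicity by a Jacobi matrix from \cite{AMB}. The eigenvalue argument in Section~\ref{s:windows} is that of Wegner \cite{We}. Shadowing is a classical way to compare a system with its random perturbations \cite{Ki}, and small noise was applied to standard maps in \cite{BXY}. Section~\ref{s:mix} is a quantitative Hopf argument, and the energy estimate of Section~\ref{s:diff} is in the spirit of \cite{KV}.

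\subsection{Applications and related settings}\

\medskip
\noindent\textbf{A pendulum with slowly oscillating torque.}
Let $H_0=\frac12(I-\cos2\pi\tau)^2$ and $H_1=\kappa\cos2\pi\theta$, so that $\ddot\theta=2\pi\eps(\kappa\sin2\pi\theta+\sin2\pi\eps t)$. Fix $[I_-,I_+]\subset(-1,1)$. The two twists are $\pi^{-1}\arccos I$ and $1-\pi^{-1}\arccos I$, so (H2) holds. Condition (H1) means that $\mathsf e=\kappa/\sqrt{1-I^2}<1$. As $\kappa\to0$, the function $\Delta_j/\kappa$ converges smoothly to a nonzero sinusoid, so (H3) holds for small $\kappa>0$. The relation defining $h_j$ is Kepler's equation, and its Bessel expansion gives
\[
\sigma^2(I)=8\pi\sqrt{1-I^2}\,\sum_{l\ge1}\frac{J_l(l\mathsf e)^2}{l}.
\]

\noindent\textbf{Two degrees of freedom.}
Wave--particle interactions are usually described by $H_0(I,p,q)+\eps H_1(I,\theta,p,q)$ with the symplectic form $dI\wedge d\theta+\eps^{-1}dp\wedge dq$. Near a regular closed level curve of $H_0(I_*,\cdot,\cdot)$, choose action--angle coordinates $(P,\tau)$ that do not depend on $I$. Solving for $P$ on an energy level gives a system of the form \eqref{e:ode} for $I$ near $I_*$. Whenever this system satisfies (H1)--(H3), Theorem~\ref{t:main} applies with the number of slow revolutions as the clock.

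\subsection{Plan of the paper}
Section~\ref{s:props} states four propositions, and Section~\ref{s:diff} derives the theorem and its corollary from them. Section~\ref{s:segments} describes hyperbolic orbit segments. Propositions~\ref{p:windows}--\ref{p:mix} are proved in Sections~\ref{s:windows}--\ref{s:mix}, and Proposition~\ref{p:reduction} in Appendix~\ref{app}.

\section{Main propositions}\label{s:props}

Put $\delta=\sqrt\eps$. The hypotheses are open in $I$. We can therefore fix compact intervals $\cI_0$ and $\cI$, with $[I_-,I_+]\subset\operatorname{int}\cI_0$ and $\cI_0\subset\operatorname{int}\cI$, such that they hold near $\cI$. Let $M_0=\cI_0\times\T$ and $M=\cI\times\T$.

\begin{defn}
A sequence of maps $F_n=T_n\circ K_n$, $n\in\mathbb Z$, defined near $M$ is \emph{admissible} with constant $C_0$ if
\[
K_n(I,\xi)=\big(I+\delta g_n(I,\xi),\ \xi+\delta f_n(I,\xi)\big),\qquad
T_n(I,\xi)=\big(I,\ \xi+\delta^{-2}\Phi_n(I)\big),
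\]
the maps $K_n$ preserve area, the $C^3$ norms of $g_n,f_n,\Phi_n$ are at most $C_0$, and
\[
|\partial_\xi g_n|+|\partial_\xi^2g_n|\ge 1/C_0,\qquad |\Phi_n'-\Theta_n'|\le C_0\delta .
\]
\end{defn}

Orbits are written $z_{n+1}=F_n(z_n)$, $z_n=(I_n,\xi_n)$. An orbit segment of bounded length that meets $M_0$ stays in $M$. The area of a set of segments can be computed at any of their times. Throughout, $\delta$ is small. Constants $C,c>0$ may depend on $C_0$ and on the fixed lengths of the segments. All estimates, including the terms $o(1)$, are uniform over admissible sequences and over the choice of the time origin.

\begin{prop}\label{p:reduction}
There are $C_0$ and $\beta_0\ge0$ with the following property. For small $\eps$ there are a $k$-periodic admissible sequence and an area-preserving embedding $\Pi:M\to\R\times\T$ such that:
\begin{itemize}
\item $K_n$ is exact symplectic, and $g_n\to\Delta_n$ in $C^3$ as $\eps\to0$;
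\item the derivatives of $\Pi$ and $\Pi^{-1}$ are $O(\delta^{-\beta_0})$;
\item if $z_0=\Pi(I(0),\theta(0))$, then $I(t)=I_{\lfloor k\eps t\rfloor}+O(\delta)$ for as long as the action stays in $\cI_0$.
\end{itemize}
\end{prop}

To express hyperbolicity, put $y=\delta^{-2}I$ and lift the phases $\xi_n$ to $\R$. In the coordinates $(\xi,y)$,
\[
DF_n=\begin{pmatrix}A_n&B_n\\ \delta^{-1}\partial_\xi g_n&D_n\end{pmatrix},\qquad
D_n=1+\delta\partial_Ig_n,\qquad B_n=\Phi_n'(I+\delta g_n)D_n+\delta^3\partial_If_n,
\]
and the determinant is $1$. Since $B_n$ is bounded away from zero, two consecutive phases determine $y_n=Y_n^-(\xi_n,\xi_{n+1})$ and $y_{n+1}=Y_n^+(\xi_n,\xi_{n+1})$. With $x_n=d\xi_n$ and $b_n=1/B_n$,
\begin{equation}\label{e:dY}
dY_n^-=b_n(x_{n+1}-A_nx_n),\qquad dY_n^+=b_n(D_nx_{n+1}-x_n).
\end{equation}
A sequence $\xi_p,\dots,\xi_q$ is an orbit segment if and only if
\[
E_n:=Y^+_{n-1}(\xi_{n-1},\xi_n)-Y_n^-(\xi_n,\xi_{n+1})=0\qquad\text{for }p<n<q.
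\]
The differential of $E$ is the Jacobi matrix
\begin{equation}\label{e:L}
(Lx)_n=V_nx_n-b_{n-1}x_{n-1}-b_nx_{n+1},\qquad
V_n=\frac{\delta^{-1}\partial_\xi g_n+b_n}{D_n}+b_{n-1}D_{n-1}.
\end{equation}
Let $L_{(p,q)}$ be its restriction to the indices $p<n<q$. Solving $Lx=0$ with $x_p=0$ gives
\begin{equation}\label{e:det}
\frac{\partial\xi_q}{\partial y_p}=\frac{\det L_{(p,q)}}{b_p\cdots b_{q-1}} .
\end{equation}

Choose $\ell$ so that the nonzero derivative in (H2) can be taken of order at most $\ell$ everywhere on $\cI$. Set
\[
\eta=\frac1{100\ell},\qquad \lambda=\delta^{1-\eta},\qquad a_n=|\partial_\xi g_n(z_n)|.
\]

\begin{defn}
A time $n$ is \emph{critical} for an orbit if $a_n\le\lambda$. The window $[n,n+W]$ is \emph{regular} if it contains at most two critical times and $\|L_{(p,q)}^{-1}\|\le\delta^{-2}$ for all $n\le p<q\le n+W$.
\end{defn}

\begin{prop}\label{p:windows}
For every fixed $W$, the set of $z_0\in M_0$ for which $[0,W]$ is not regular has area $O(\delta^{2+\eta})$.
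\end{prop}

We need $\delta^{-2}$ iterations, so the exponent must exceed $2$. This is why windows with one or two critical times cannot be discarded.

Regular windows allow us to reset the orbit at every step. Let $\beta=\beta_0+20$, and let $\nu_n$ be independent random vectors with a fixed smooth density supported in the unit disc. Define the \emph{reset chain} by
\[
z_{n+1}=F_n^\nu(z_n):=F_n(z_n)+\delta^\beta\nu_n .
\]
For each realization $\nu$, the sequence $F^\nu_n$ is admissible with constant $2C_0$. Indeed, one adds $\delta^\beta\nu_n$ to $K_n$ and translates the argument of $\Phi_n$.

For an orbit, let $\ft$ be the first $n\ge0$ with $I_n\notin(I_-,I_+)$. Let $X^\delta$ be the piecewise linear path with $X^\delta(n\delta^2/k)=I_{n\wedge\ft}$, and let $\tilde X^\delta$ be the same path for the reset chain.

\begin{prop}\label{p:reset}
Suppose that $z_0$ has a density $\rho=O(1)$ supported in $(I_-,I_+)\times\T$, with Lipschitz constant $O(\delta^{-\beta_0})$. Then $\E\Psi(X^\delta)-\E\Psi(\tilde X^\delta)\to0$ for every bounded Lipschitz function $\Psi$ on $C[0,T]$.
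\end{prop}

The last proposition is the mixing estimate. It says that a function which is almost carried along by the dynamics has very little correlation with a later phase.

\begin{prop}\label{p:mix}
There is $m$ such that the following holds for every admissible sequence. Let $v_{-m},\dots,v_m$ be functions supported in $M_0$, bounded by $1$, with Lipschitz constants at most $\delta^{-\beta}$. Let $\|\phi\|_{C^1}\le1$ and $\int_\T\phi(I,\xi)\,d\xi=0$ for all $I$. Then
\[
\left|\int v_{-m}(z_{-m})\,\phi(z_0)\,dz_0\right|\le o(1)\,\mathcal E,
\qquad\text{where}\quad
\mathcal E=\delta+\sum_{n=-m}^{m-1}\|v_{n+1}\circ F_n-v_n\|_{L^2}.
\]
\end{prop}

\section{Diffusion argument}\label{s:diff}

Here $F_n$ is the sequence of Proposition~\ref{p:reduction}, and $z_n$ denotes the reset chain.

\begin{lem}\label{l:dynkin}
Fix an open interval $O\subset(I_-,I_+)$, a function $u\in C^3(\cI)$ and a constant $C_1$. Start the chain at a time $n_1$ from a measure on $O\times\T$ with density at most $C_1$, and let $\ft$ be its first exit time from $O\times\T$. Then, uniformly in this measure and in $0\le n_2-n_1\le C_1\delta^{-2}$,
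\[
\E\Big[u(I_{n_2\wedge\ft})-u(I_{n_1})-\frac{\delta^2}{k}\sum_{n_1\le n<n_2\wedge\ft}\cA u(I_n)\Big]=o(1).
\]
\end{lem}

\begin{proof}
Let $\rho_n$ be the density of $z_n$ on the event $\{\ft\ge n\}$, and let $\chi$ be the indicator of $O\times\T$. Then $\rho_{n+1}$ is the convolution of $(\chi\rho_n)\circ F_n^{-1}$ with the density of $\delta^\beta\nu_n$. Hence $\rho_n\le C_1$, and for $n>n_1$ the Lipschitz constant of $\rho_n$ is $O(\delta^{-\beta})$. Expanding the square and using area preservation,
\[
\E_\nu\|\rho_{n+1}\circ F_n^\nu-\chi\rho_n\|_2^2=\|\chi\rho_n\|_2^2-\|\rho_{n+1}\|_2^2 .
\]
Also $\|\rho_n-\chi\rho_n\|_2^2=\|\rho_n\|_2^2-\|\chi\rho_n\|_2^2$. Therefore the numbers $e_n^2=\E_\nu\|\rho_{n+1}\circ F_n^\nu-\rho_n\|_2^2$ satisfy
\begin{equation}\label{e:energy}
\sum_{n\ge n_1}e_n^2\le2\|\rho_{n_1}\|_2^2\le C.
\end{equation}

Let $\phi_n$ be functions with zero mean in $\xi$ and bounded $C^1$ norms. For $n>n_1+m$ and each $\nu$, apply Proposition~\ref{p:mix} to the maps $F^\nu_{n+i}$ and the functions $v_i=\rho_{n+i}/C$. Averaging over $\nu$ gives
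\[
\big|\E[\phi_n(z_n);\ \ft\ge n-m]\big|\le o(1)\Big(\delta+\sum_{|i-n|\le m}e_i\Big).
\]
Replacing the event by $\{\ft>n\}$ costs at most $C\,\mathbb P(n-m\le\ft\le n)$, and these errors have a bounded sum. By \eqref{e:energy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:osc}
\sum_{n_1\le n<n_2}\big|\E[\phi_n(z_n);\ \ft>n]\big|=o(\delta^{-1}).
\end{equation}

Now $u(I_{n+1})-u(I_n)=\delta\psi_n(z_n)+O(\delta^3)$, where $\psi_n=g_nu'+\frac12\delta g_n^2u''$. Exactness of $K_n$ means that $\int(I+\delta g_n)(1+\delta\partial_\xi f_n)\,d\xi=I$. Area preservation gives $\partial_\xi f_n=-\partial_Ig_n+O(\delta)$. Thus
\[
\int g_n\,d\xi=\frac\delta2\,\partial_I\!\int g_n^2\,d\xi+O(\delta^2),
\qquad
\int\psi_n\,d\xi=\frac\delta2\Big(u'\!\int\Delta_n^2\,d\xi\Big)'+o(\delta).
\]
We apply \eqref{e:osc} to $\phi_n=\psi_n-\int\psi_n\,d\xi$. The remaining terms can be grouped into periods of length $k$, during each of which $I_n$ changes by $O(\delta)$. This gives the claim.
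\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:kinetic}]
By approximation in $L^1$, we may assume that the initial density is smooth and compactly supported in $(I_-,I_+)\times\T$. Its image under $\Pi$ satisfies the assumptions of Proposition~\ref{p:reset}. The density of $z_n$ on $\{\ft>n\}$ is bounded uniformly in $n$. By the Markov property, Lemma~\ref{l:dynkin} can therefore be applied from any time $n_1$, with any weight in $[0,1]$ that depends on the past.

We first prove tightness of $\tilde X^\delta$. Fix $r>0$ and a time interval of length $s_0<r^2$. Cut $(I_-,I_+)$ into finitely many intervals of length at most $\sqrt{s_0}$. Consider the event, of probability $P$, that at the beginning of the time interval the chain has not been stopped and its action lies in the piece centered at $I_*$. Take $O=(I_*-r,I_*+r)\cap(I_-,I_+)$. The lemma with $u=(I-I_*)^2$ bounds the stopped second moment on this event by $Cs_0P+o(1)$. Since $|\cA(I-I_*)^4|\le C(I-I_*)^2$, a second application bounds the fourth moment by $Cs_0^2P+o(1)$. Hence $\tilde X^\delta$ moves by more than $3r$ during the time interval with probability at most $Cr^{-4}s_0^2+o(1)$. Summing over $T/s_0$ intervals proves tightness.

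Let $X$ be a limit point. If $\cA u(I_\pm)=0$, the sum in Lemma~\ref{l:dynkin} can be continued beyond $\ft$ along the stopped path, with an error $O(\delta)$. So $u(X_s)-\int_0^s\cA u(X_{s'})\,ds'$ is a martingale. We may take for $u$ any Dirichlet eigenfunction of $\cA$ and any solution of $\cA u=0$. If $\cA u=-\mu u$, we obtain
\[
\E\big[u(X_{s_2})\mid X_s,\ s\le s_1\big]=e^{-\mu(s_2-s_1)}u(X_{s_1}).
\]
These functions span a dense subspace of $C[I_-,I_+]$, so $X$ is the stopped diffusion. By Proposition~\ref{p:reset}, $X^\delta$ has the same limit.

Finally, apply this conclusion to a slightly larger interval. Until the exit from that interval, $I(s/\eps^2)=X^\delta(s)+O(\delta)$ by Proposition~\ref{p:reduction}. A nondegenerate diffusion crosses a level immediately after reaching it. Thus the exit time from $(I_-,I_+)$ and the path stopped at that time are continuous functionals at almost every limit path. Their joint convergence proves the theorem and the corollary.
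\end{proof}

\section{Control of hyperbolic segments}\label{s:segments}

On a segment of bounded length all actions equal $I_*+O(\delta)$ for some $I_*$. We freeze this value and write $G_n=g_n(I_*,\cdot)$. In terms of phases, the restriction on the actions reads $\xi_{n+1}-\xi_n=\delta^{-2}\Phi_n(I_*)+O(\delta^{-1})$, which is a convex condition. For every such sequence, whether or not it is an orbit,
\begin{equation}\label{e:frozen}
V_n=\delta^{-1}G_n'(\xi_n)+O(1),\qquad b_n=1/\Phi_n'(I_*)+O(\delta).
\end{equation}
On an orbit, $a_n=|G_n'(\xi_n)|+O(\delta)$.

The zeros of $G_n'$ are uniformly separated. They cut $\R$ into intervals that we call \emph{arcs}. The number $|G_n'(\xi)|$ is comparable to the distance from $\xi$ to the nearest zero, and $G_n(\xi)$ is within $C|G_n'(\xi)|^2$ of a critical value of $G_n$.

Suppose that $|G_n'(\xi_n)|\ge c\lambda$ for $p<n<q$. Then $\|L_{(p,q)}^{-1}\|\le C\delta^\eta$ by diagonal dominance. By \eqref{e:det}, $(\xi_p,\xi_q)$ are local coordinates on the space of orbits, and $d\xi\,dy=\sJ\,d\xi_p\,d\xi_q$ with
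\begin{equation}\label{e:jac}
\sJ=(1+o(1))\prod_{p\le n<q}\frac1{|\Phi_n'(I_*)|}\prod_{p<n<q}\frac{\delta}{|G_n'(\xi_n)|}.
\end{equation}

\begin{lem}\label{l:correct}
(a) Let $\xi,\xi'$ be orbit segments on $[p,q]$, and let $a\ge\lambda$. Suppose that for $p<n<q$ the points $\xi_n,\xi_n'$ lie in the same arc and $|G_n'|\ge ca$ at both. If $\xi_q=\xi_q'$, then
\[
|\xi_n-\xi'_n|\le(C\delta/a)^{n-p}|\xi_p-\xi_p'|.
\]
The same holds with the two ends exchanged. In particular, the segments coincide if both end phases agree.

(b) Let $\xi^\circ$ be any sequence with $a_n^\circ=|G_n'(\xi_n^\circ)|\ge c\lambda$ for $p<n<q$. Let $r_p,r_q=O(1)$, and suppose that for $p<n<q$
\[
r_n=o(a_n^\circ),\qquad |E_n(\xi^\circ)|+r_{n-1}+r_{n+1}=o(a_n^\circ r_n/\delta).
\]
Then every pair of end phases in the box $\{|\xi_n-\xi_n^\circ|\le r_n,\ p\le n\le q\}$ is joined by exactly one orbit segment in this box. It depends smoothly on the end phases, and $G_n'(\xi_n)=(1+o(1))G_n'(\xi_n^\circ)$ for $p<n<q$.
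\end{lem}

\begin{proof}
(a) Integrate $dE$ along the straight line from $\xi$ to $\xi'$. On this line $G_n'$ keeps its sign and is at least a constant times $a$ in modulus. By \eqref{e:frozen}, $x=\xi'-\xi$ satisfies $|x_n|\le(C\delta/a)(|x_{n-1}|+|x_{n+1}|)$. Induction starting from $x_q=0$ gives $|x_n|\le(2C\delta/a)|x_{n-1}|$.

(b) On the faces $\xi_n=\xi_n^\circ\pm r_n$ we have
\[
E_n=E_n(\xi^\circ)\pm(1+o(1))\delta^{-1}G_n'(\xi_n^\circ)r_n+O(r_{n-1}+r_{n+1}).
\]
So $E_n$ has opposite signs on these faces, and the Poincar\'e--Miranda theorem gives a zero. Uniqueness follows from (a), and smoothness from the implicit function theorem.
\end{proof}

A \emph{cell} is an annulus on which $\lfloor y\rfloor$ is constant. There are $O(\delta^{-2})$ cells, and $dI=\delta^2dy$. Hence a bound on the measure $d\xi\,dy$ that holds in every cell gives a bound of the same order on the total area.

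Consider a set of orbit segments on $[p,q]$ with no critical time strictly between $p$ and $q$. Assume that the cell of one of $y_{p+1},\dots,y_q$ is prescribed. Normalize the lifts by $\xi_p\in[0,1)$. Divide the set into \emph{classes} $\alpha$ according to the cells of $y_{p+1},\dots,y_q$ and the arcs containing $\xi_p,\dots,\xi_q$. Let $w_\alpha$ be the supremum of $\sJ$ on the class.

\begin{lem}\label{l:count}
We have $\sum_\alpha w_\alpha\le C$. Suppose in addition that, for some $p<n<q$, all the segments satisfy $a_n\ge a\ge\lambda$ and have $G_n(\xi_n)$ in a given interval of length $R\delta$, where $R\ge1$. Then $\sum_\alpha w_\alpha\le CR\delta/a$.

In either case, for $Z,Z'\subset\T$ the segments with $\xi_p\in Z$ and $\xi_q\in Z'$ have $d\xi\,dy$-measure at most $|Z||Z'|\sum_\alpha w_\alpha$.
\end{lem}

\begin{proof}
The cells determine the differences $\xi_{n+1}-\xi_n$ up to $O(1)$, so they leave $O(1)$ choices for the arcs. The cells are in turn determined by the integers
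\[
m_n=\lfloor y_{n+1}\rfloor-\lfloor y_n\rfloor=\delta^{-1}G_n(\xi_n)+O(1),\qquad p<n<q.
\]
The factor $\delta/|G_n'(\xi_n)|$ in \eqref{e:jac} is always at most $1$. If $m_n\delta$ is at distance $l\delta$ from the set of critical values of $G_n$, and $l\ge C$, then this factor is at most $C(\delta/l)^{1/2}$. Its sum over $m_n$ is therefore at most $C+C\sum_{l\le C/\delta}(\delta/l)^{1/2}\le C$. Multiplying over $n$ gives the first bound. Under the additional assumption, one of the $m_n$ takes only $O(R)$ values, each with a factor $O(\delta/a)$. The last claim holds because $(\xi_p,\xi_q)$ is injective on each class, by Lemma~\ref{l:correct}(a).
\end{proof}

Suppose now that $p$ and $q$ are both critical. We split each class into at most four, according to the zeros of $G_p'$ and $G_q'$ near which $\xi_p$ and $\xi_q$ lie. Then the end phases vary by $O(\lambda)$ within a class. Apply Lemma~\ref{l:correct}(b) to one segment of the class, with $r_p=r_q=C\lambda$ and $r_n=\delta^{1-\eta/2}$ in between. We obtain a smooth family of orbits parametrized by a square of side $O(\lambda)$ in $(\xi_p,\xi_q)$, which we call a \emph{bridge}. It contains the whole class by Lemma~\ref{l:correct}(a), and $\sJ\le2w_\alpha$ on it.

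\section{Proof of Proposition~\ref{p:windows}}\label{s:windows}

The proposition follows from the next two lemmas by summing over the finitely many choices of times in the window.

\begin{lem}\label{l:wegner}
The orbits with at most two critical times in $(p,q)$ and with $\|L_{(p,q)}^{-1}\|>\delta^{-2}$ form a set of area $O(\delta^3)$.
\end{lem}

\begin{proof}
There must be at least one critical time. Denote the critical times by $i\le j$, where $i=j$ is allowed. Let $\sM$ be the Schur complement of $L_{(p,q)}$ on these times, a symmetric matrix of size one or two. The eliminated block has inverse $O(\delta^\eta)$, so $\|L_{(p,q)}^{-1}\|\le C(1+\|\sM^{-1}\|)$. We must therefore estimate the area where $\sM$ has an eigenvalue of size $O(\delta^2)$.

\smallskip
\noindent\textbf{Removing the outer times.}
Let $\sM^\circ$ be the corresponding Schur complement of $L_{(i-1,j+1)}$. Then $\sM$ is obtained from $\sM^\circ$ by subtracting $b_{i-1}^2\sS_{i-1}$ from the diagonal entry at $i$ and $b_j^2\sS_{j+1}$ from the diagonal entry at $j$. Here $\sS_p=\sS_q=0$ and
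\[
\sS_n=\frac{\chi(a_n/\lambda)}{V_n-b_{n-1}^2\sS_{n-1}}\quad(p<n<i),\qquad
\sS_n=\frac{\chi(a_n/\lambda)}{V_n-b_n^2\sS_{n+1}}\quad(j<n<q).
\]
We have inserted a smooth cutoff $\chi$ that vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. It changes nothing on the set under consideration. It makes $\sS_n$ a smooth function on the space of all orbits, with $|\sS_n|\le C\delta^\eta$.

A variation of an orbit is a solution of $Lx=0$. By \eqref{e:dY}, $|dI_n|$ is bounded both by $C\delta^2(|x_{n-1}|+|x_n|)$ and by $C\delta(|x_n|+|x_{n+1}|)$. Hence \eqref{e:L} gives
\begin{equation}\label{e:var}
\begin{gathered}
dV_n=\delta^{-1}G_n''(\xi_n)x_n+O(|x_{n-1}|+|x_n|),\\
|db_n|+|d(\partial_\xi g_n)|\le C\big(|x_n|+\min(|x_{n-1}|,|x_{n+1}|)\big).
\end{gathered}
\end{equation}
We claim that $|d\sS_n|\le C\delta^{2\eta-1}(|x_{n-1}|+|x_n|)$ for $n>j$, and argue by downward induction. On the support of the cutoff, $|V_n|\ge c\delta^{-\eta}$ and $|x_{n+1}|\le C|V_n|(|x_{n-1}|+|x_n|)$. In units of $|x_{n-1}|+|x_n|$, differentiating $\chi$ contributes $C\lambda^{-1}\delta^\eta$, differentiating $V_n$ contributes $C\delta^{-1}\delta^{2\eta}$, and differentiating $b_n^2\sS_{n+1}$ contributes $C|V_n|^{-1}\delta^{2\eta-1}$. This proves the claim. In the same way, $|d\sS_n|\le C\delta^{2\eta-1}(|x_n|+|x_{n+1}|)$ for $n<i$.

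\smallskip
\noindent\textbf{Monotonicity of the eigenvalues.}
Let $i<j$, and consider a variation within a bridge on $[i,j]$ with $|x_i|,|x_j|\le1$. Then $|x_n|\le1$ between $i$ and $j$. Since $V_i,V_j=O(\delta^{-\eta})$, we also have $x_{i-1},x_{j+1}=O(\delta^{-\eta})$. Moreover, $\|d(L_{(i,j)}^{-1})\|\le C\delta^{2\eta-1}$. Together with the preceding estimates, this gives
\begin{equation}\label{e:dM}
d\sM=\delta^{-1}\operatorname{diag}\big(G_i''(\xi_i)x_i,\ G_j''(\xi_j)x_j\big)+O(\delta^{\eta-1}),
\end{equation}
and the same formula holds for $\sM^\circ$. On the bridge, $G_i''$ and $G_j''$ have constant signs and are bounded away from zero. Take $x_i,x_j$ equal to these signs. Along each line in this direction, both eigenvalues of $\sM$ increase with speed at least $c/\delta$. So the exceptional part of the line has length $O(\delta^3)$. Integrating over the lines and summing the weights by Lemma~\ref{l:count} proves the bound.

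If $i=j$, we vary $\xi_i$ with $I_i$ fixed, within each of the $O(1)$ intervals where $a_i\le\lambda$. Again $x_{i\pm1}=O(\delta^{-\eta})$, and the scalar version of \eqref{e:dM} gives the same bound.
\end{proof}

\begin{lem}\label{l:triple}
Let $p<0<q$. The orbits for which $p,0,q$ are successive critical times form a set of area $O(\delta^{2+\eta})$.
\end{lem}

\begin{proof}
Put $a=\delta^{1/10}$.

\smallskip
\noindent\textbf{Case 1: $a_1>a$.} Here $q\ge2$. Fix a bridge on $[p,0]$ and a value of $\xi_p$. This leaves a curve of orbits, parametrized by $\xi_0$ in an interval of length $O(\lambda)$. Along it, $b_0\,d\xi_1/d\xi_0=\mu$, where $\mu$ is the diagonal entry at $0$ of the matrix $\sM^\circ$ for the pair $p,0$. We have $\mu=O(\delta^{-\eta})$. By \eqref{e:dM}, $\mu$ is monotone with $|\mu'|\ge c/\delta$. After removing an interval of length $O(\delta^{1.4})$, we are left with at most two intervals on which $|\mu|\ge\delta^{0.4}$.

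Along the curve, $\xi_1$ and $y_1$ vary by $O(\delta^{1-2\eta})$. Divide the points of the curve that belong to our set into classes $\gamma$ on $[0,q]$. Lemma~\ref{l:count}, with $n=1$ and $R=C\delta^{-2\eta}$, gives
\[
\sum_\gamma w_\gamma\le C\delta^{0.9-2\eta}.
\]
On the bridge of $\gamma$ we can write $\xi_1=\Xi_\gamma(\xi_0,\xi_q)$. Here $|\partial\Xi_\gamma/\partial\xi_0|\le C\delta/a=C\delta^{0.9}$ by diagonal dominance, and $|\partial\Xi_\gamma/\partial\xi_q|\le Cw_\gamma$ by \eqref{e:det}. Fix one value $\xi_q^\circ$ on this bridge. The points of class $\gamma$ satisfy
\[
|\xi_1(\xi_0)-\Xi_\gamma(\xi_0,\xi_q^\circ)|\le C\lambda w_\gamma .
\]
On each of the two intervals, the function inside the modulus has derivative at least $c\delta^{0.4}$ in absolute value. So our set meets the curve in total length at most
\[
C\delta^{1.4}+C\lambda\delta^{-0.4}\delta^{0.9-2\eta}\le C\delta^{1.4}.
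\]
Integrating over $\xi_p$ and summing over the bridges on $[p,0]$ gives area $O(\lambda\delta^{1.4})=O(\delta^{2.4-\eta})$.

\smallskip
\noindent\textbf{Case 2: $a_{-1}>a$.} Exchange the roles of $[p,0]$ and $[0,q]$. Lemma~\ref{l:count} and \eqref{e:dM} are symmetric in the two ends, so the same bound follows.

\smallskip
\noindent\textbf{Case 3: $a_{-1},a_1\le a$.} By Lemma~\ref{l:count} on $[p,0]$, each cell of $y_0$ contributes $O(\lambda^2)$. We show that few cells can occur. Group the cells into blocks of $R=\lfloor a^{-1/(3\ell)}\rfloor$ consecutive ones, and freeze $I_*$ inside a block. Modulo $1$, the phases $\xi_{\pm1}$ are within $O(a)$ of zeros of $G'_{\pm1}$, and $\xi_0$ is within $O(\lambda)$ of a zero of $G_0'$. There are $O(1)$ such triples of zeros.

Suppose that two orbits in the block have the same triple, and that their values of $y_0$ differ by $u$ with $1\le|u|\le R$. Their values of $g_0$ differ by $O(R\delta^2+\lambda^2)$, so their values of $y_1$ differ by $u+O(a)$. Since $\xi_{n+1}-\xi_n=\delta^{-2}\Phi_n(I_{n+1})+O(\delta)$, there are integers $P,Q=O(R)$ with
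\[
\Theta_{-1}'(I_*)\,u=P+O(a),\qquad \Theta_0'(I_*)\,u=Q+O(a).
\]
Here $P\ne0$, and hence $|\Theta_0'/\Theta_{-1}'-Q/P|\le Ca$ on the whole block. By (H2) and the sublevel set estimate for functions with a nonvanishing derivative of order at most $\ell$, this inequality holds on a set of length $O(a^{1/\ell})$ for each pair $P,Q$. Such blocks thus make up a fraction $O(R^2a^{1/\ell})$ of all blocks. In every other block only $O(1)$ cells occur. The total area is at most
\[
C\lambda^2\big(R^2a^{1/\ell}+R^{-1}\big)\le C\delta^{2-2\eta+1/(30\ell)}\le C\delta^{2+\eta}.\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{p:reset}}\label{s:reset}

We begin by joining overlapping windows. The next lemma plays the role of the concatenation lemma of \cite{DFO}. In this section sequences carry the supremum norm. Let $w=3/\eta$ and $W=6w+3$.

\begin{lem}\label{l:concat}
If $[n,n+W]$ is regular for all $0\le n\le N$, then $\|L_{(0,N)}^{-1}\|\le\delta^{-3}$.
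\end{lem}

\begin{proof}
Let $x_0=x_N=0$ and $f=L_{(0,N)}x$. Call $n$ \emph{quiet} if $n\in\{0,N\}$, or if no time in $(0,N)$ within distance $w$ of $n$ is critical. At a noncritical time, $|x_n|\le C\delta^\eta(\|f\|+|x_{n-1}|+|x_{n+1}|)$. Iterating this $w$ times gives $|x_n|\le\|f\|+C\delta^3\|x\|$ at every quiet time.

Among three consecutive blocks of $2w+1$ times, one has no critical time, and its midpoint is quiet. So successive quiet times $p<q$ satisfy $q-p\le W$. For $p<n<q$, regularity gives
\[
|x_n|\le C\delta^{-2}(\|f\|+|x_p|+|x_q|)\le C\delta^{-2}\|f\|+C\delta\|x\|.
\]
Taking the maximum over $n$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:reset}]
Fix $\nu$. For an orbit $\tilde z_n$ of $F^\nu$, let $N=\ft\wedge\lceil kT\delta^{-2}\rceil$. Let $\cG_\nu$ be the set of initial points in $(I_-,I_+)\times\T$ such that, for all $n\le N$, the window $[n,n+W]$ is regular and $|\tilde I_n-I_\pm|>\delta^3$. By Proposition~\ref{p:windows} and area preservation, its complement has area $O(\delta^\eta)$.

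Take $\tilde z_0\in\cG_\nu$. Let $\tilde\xi$ be its sequence of phases and $\tilde L$ its matrix $L_{(0,N)}$. The second derivatives of $Y_n^\pm$ are $O(\delta^{-2})$ by \eqref{e:dY}. Consequently the functions $E_n$ for $F$ and for $F^\nu$ differ by $O(\delta^{\beta-2})$ in $C^1$. Keep $\xi_0=\tilde\xi_0$ and $\xi_N=\tilde\xi_N$ fixed. By Lemma~\ref{l:concat}, the map $\xi\mapsto\xi-\tilde L^{-1}E(\xi)$ is a contraction of the ball of radius $\delta^6$ around $\tilde\xi$. Its fixed point is an orbit $z_n$ of $F$, and
\[
\|\xi-\tilde\xi\|\le C\delta^{\beta-5},\qquad |z_n-\tilde z_n|\le C\delta^{\beta-5}\quad(0\le n\le N).
\]
In particular, the two orbits have the same value of $N$. Put $\Lambda_\nu(\tilde z_0)=z_0$.

The map $\Lambda_\nu$ is injective. Indeed, two points with the same image have the same $N$ and the same end phases, and their phases differ by $O(\delta^{\beta-5})$. The same contraction, applied to the equations of $F^\nu$, shows that they coincide.

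Near each point of $\cG_\nu$, the map $\Lambda_\nu$ is the restriction of a smooth map that preserves $(\xi_0,\xi_N)$. Its Jacobian is the ratio of the expressions \eqref{e:det} for the two orbits. The coefficients $V_n,b_n$ of these orbits differ by $O(\delta^{\beta-7})$, so $\|\tilde L^{-1}L_{(0,N)}-\mathrm{Id}\|=O(\delta^{\beta-10})$. Thus the Jacobian is $(1+O(\delta^{\beta-10}))^{N}=1+o(1)$.

Since also $\rho\circ\Lambda_\nu=\rho+o(1)$, a change of variables gives
\[
\int_{\cG_\nu}\Psi(\tilde X^\delta)\,\rho=\int_{\Lambda_\nu(\cG_\nu)}\Psi(X^\delta)\,\rho+o(1).
\]
The choice $\Psi=1$ shows that $\Lambda_\nu(\cG_\nu)$ has probability $1-o(1)$. Both integrals can therefore be extended to the whole annulus. It remains to average over $\nu$.
\end{proof}

\section{Proof of Proposition~\ref{p:mix}}\label{s:mix}

We first show that $v_0$ is close to a function of the action. To do this we replace the past of an orbit by an independent one, and use that a hyperbolic block forgets the replacement.

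Choose an integer $w$ with $0.4(w-3)>\beta+2$, and let $m=2w+6$. Let $h=c_0\delta$, where the constant $c_0$ is fixed below. Call $Q_l=[lh,(l+1)h)\times\T$ a \emph{box}.

\begin{lem}\label{l:poincare}
There is a function $U(I)$, constant on each box, with $\|v_0-U\|_{L^{6/5}}\le C\mathcal E$.
\end{lem}

\begin{proof}
Define sets of orbits by
\begin{align*}
\cG^-&=\{a_i\ge\delta^{0.49}\text{ for }-w<i\le-2\},\\
\cG_n^+&=\{a_n\ge\delta^{0.49}\text{ and }a_i\ge\delta^{0.6}\text{ for }n<i<n+w\}.
\end{align*}
An annulus of height $h$ stays, for a bounded time, in an annulus of height $O(\delta)$. By area preservation, each of these sets fills a fraction $1-o(1)$ of it. We only consider the $O(1/\delta)$ boxes near $M_0$, and put $U=0$ on the others.

\smallskip
\noindent\textbf{Exchanging the past.}
Fix $l$ and freeze $I_*=lh$. Let $\zeta_*$ maximize $|G_{-1}'|$. If $c_0$ is small, then $G_{-1}$ maps an interval around $\zeta_*$ on which $|G_{-1}'|\ge c$ onto $G_{-1}(\zeta_*)+[-2c_0,2c_0]$. Take any two orbits $z,z'$ with
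\begin{equation}\label{e:pair}
z\in\cG^-,\quad I_{-1}\in lh-\delta G_{-1}(\zeta_*)+[0,h);
\qquad z'\in\cG_0^+,\quad z_0'\in Q_l\cup Q_{l+1}.
\end{equation}
There is a point $\zeta$ in that interval with $\delta G_{-1}(\zeta)=I_0'-I_{-1}$. Lift the two orbits so that $\xi_{-1},\xi_{-1}'\in[\zeta,\zeta+1)$, and form the sequence
\[
\xi^\circ=(\xi_{-w},\dots,\xi_{-2},\ \zeta,\ \xi'_0,\dots,\xi'_w).
\]
Then $E_n(\xi^\circ)=0$ for $n\notin\{-2,-1,0\}$. Since the $b_n$ are bounded, $E_{-2}$ and $E_0$ are $O(1)$. By \eqref{e:dY}, $Y^+$ has bounded derivatives, and $Y^+_{-1}-Y^-_{-1}=\delta^{-1}g_{-1}$. Hence also
\[
E_{-1}(\xi^\circ)=y_{-1}-y_0'+\delta^{-1}G_{-1}(\zeta)+O(1)=O(1).
\]
Apply Lemma~\ref{l:correct}(b) with $r_{\pm w}=0$, with $r_n=\delta^{0.5}$ for $n=-2,-1,0$, and with $r_n=\delta^{0.7}$ otherwise. This gives an orbit $z''$. Lemma~\ref{l:correct}(a), used on $[-w,-2]$ and on $[0,w]$, yields
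\begin{equation}\label{e:forget}
|z''_{-w}-z_{-w}|+|z''_w-z'_w|\le\delta^{\beta+1}.
\end{equation}

Consider the map $(z,z')\mapsto(z_0'',\xi_{-1},\xi'_{-1})\in M\times\T^2$. It has bounded multiplicity. Indeed, its value determines the lifts of $\xi_{-1}$ and $\xi_{-1}'$ up to $O(1)$ choices, and then $z$ and $z'$ by Lemma~\ref{l:correct}(a). In the local coordinates $(\xi_{-w},\xi_{-1},\xi'_{-1},\xi'_w)$ this map is the identity.

Let $\sJ,\sJ',\sJ''$ be the factors \eqref{e:jac} for $z$ on $[-w,-1]$, for $z'$ on $[-1,w]$, and for $z''$ on $[-w,w]$. In these coordinates, Lebesgue measure has density $\delta^4\sJ\sJ'$ on the source and $\delta^2\sJ''$ on the target. By \eqref{e:jac}, $\sJ''$ is comparable to $\delta\sJ\sJ'$. Therefore, for every $\varphi\ge0$,
\begin{equation}\label{e:push}
\iint\varphi(z_0'')\,dz\,dz'\le C\delta\int_{|I-lh|\le C\delta}\varphi ,
\end{equation}
where the double integral is over the pairs \eqref{e:pair}.

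\smallskip
\noindent\textbf{The estimate on $\cG_0^+$.}
Put $v^\pm(z)=v_{\pm w}(z_{\pm w})$. By the triangle inequality, $\|v^\pm-v_0\|_2\le\mathcal E$. By \eqref{e:forget} and the Lipschitz bound,
\[
|v^+(z')-v^-(z)|\le|v^+(z'')-v^-(z'')|+\delta .
\]
The orbits $z$ allowed in \eqref{e:pair} have area at least $h/2$. By \eqref{e:push}, for one of them the number $c_l=v^-(z)$ satisfies
\[
\int_{\cG_0^+\cap(Q_l\cup Q_{l+1})}|v^+-c_l|^2\le C\int_{|I-lh|\le C\delta}|v^+-v^-|^2+C\delta^3 .
\]
Let $U_0=c_l$ on $Q_l$. We sum over $l$ and use that $\cG_0^+$ fills at least half of $Q_{l+1}$. This gives
\begin{equation}\label{e:good}
\int_{\cG_0^+}|v_0-U_0|^2\le C\mathcal E^2,\qquad h\sum_l|c_{l+1}-c_l|^2\le C\mathcal E^2 .
\end{equation}

\smallskip
\noindent\textbf{Orbits that become hyperbolic later.}
For $0\le n\le w+6$, the same construction at time $n$ gives a function $U_n$. Since $|I_n-I_0|\le Ch$, the second bound in \eqref{e:good} implies $\|U_n(I_n)-U_n(I_0)\|_2\le C\mathcal E$. Also $\|v_n(z_n)-v_0(z_0)\|_2\le\mathcal E$. Hence
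\[
\int_{\cG_n^+}|v_0(z_0)-U_n(I_0)|^2\,dz_0\le C\mathcal E^2 .
\]
The set $\cG_0^+\cap\cG_n^+$ fills at least half of each box, so $\|U_n-U_0\|_2\le C\mathcal E$. Consequently the first bound in \eqref{e:good} holds on the union $\bigcup_{n\le w+6}\cG_n^+$.

We claim that the complement of this union has area $O(\delta^{1.2})$. By Lemma~\ref{l:count}, the orbits with two times $i\in[0,2w+6]$ at which $a_i<\delta^{0.6}$ have area $O(\delta^{1.2})$. Any other orbit has $w+3$ consecutive times in this range with $a_i\ge\delta^{0.6}$. If the orbit is not in the union, then $a_i<\delta^{0.49}$ at the first three of them. At the middle one, $G_i(\xi_i)$ is within $O(\delta^{0.98})$ of a critical value. Lemma~\ref{l:count}, with $R=C\delta^{-0.02}$ and $a=\delta^{0.6}$, bounds the area of this event by $C\delta^{0.98}\delta^{0.38}$. The claim follows.

Since $|v_0-U_0|\le2$, the complement contributes $O(\delta)$ to the $L^{6/5}$ norm. We take $U=U_0$.
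\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mix}]
Let $\Upsilon=v_{-m}(z_{-m})-U(I_0)$. By Lemma~\ref{l:poincare}, $\|\Upsilon\|_{6/5}\le C\mathcal E$. As $\int U\phi=0$, it suffices to estimate $\int\Upsilon\phi$.

Take an orbit with $a_n\ge\delta^{1/4}$ for $-m<n<0$. Apply Lemma~\ref{l:correct}(b) with $r_{-m}=0$, $r_0=1$, and $r_n=\delta^{1/2}$ in between. It shows that the orbit lies on a curve $\Gamma$ on which $\xi_{-m}$ is constant and $\xi_0$ runs from one integer to the next. These curves are pieces of the leaves $\{\xi_{-m}=\mathrm{const}\}$ cut along $\{\xi_0\in\mathbb Z\}$, so any two are equal or disjoint.

By \eqref{e:jac}, the conditional measure of area on $\Gamma$ is $(1+o(1))\,d\xi_0$. By \eqref{e:dY}, $I_0$ varies by $O(\delta^2)$ on $\Gamma$. Thus the conditional mean of $\phi$ is $o(1)$. By Lemma~\ref{l:correct}(a), $z_{-m}$ varies by $O(\delta^{3(m-1)/4})$ on $\Gamma$, so $v_{-m}(z_{-m})$ varies by at most $\delta^2$.

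Let $\cG$ be the union of those curves $\Gamma$ that lie in a single box. On each of them $\Upsilon$ is constant up to $\delta^2$, whence
\[
\Big|\int_{\cG}\Upsilon\phi\Big|\le o(1)\|\Upsilon\|_1+C\delta^2 .
\]
The rest of the support of $\Upsilon$ has area $O(\delta^{1/4})$. By H\"older's inequality it contributes at most $C\delta^{1/24}\|\Upsilon\|_{6/5}$. All these terms are $o(1)\,\mathcal E$.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{p:reduction}}\label{app}

The solutions of \eqref{e:ode} are the characteristic lines of
\[
\varpi=d\big(I\,d\theta-(\eps^{-1}H_0+H_1)\,d\tau\big)=dI\wedge d(\theta-\eps^{-1}\Omega_j)-dH_1\wedge d\tau,
\]
where $\Omega_j(I,\tau)=\int_{\tau_j(I)}^\tau\omega(I,\tau')\,d\tau'$. All error terms below are measured in $C^4$ with respect to the phase variables.

\medskip
\noindent\textbf{Near a resonance.}
Since $\tau_j$ is a simple zero of $\omega$, we can write $\Omega_j=\pm S^2$ near it. Here $S(I,\tau)$ is smooth, $\partial_\tau S=|\omega_j/2|^{1/2}$ at $\tau_j$, and the sign is that of $\omega_j$. Invert this relation as $\tau=\cT(I,S)$, and put
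\[
\vartheta=\theta+\partial_I\cT\cdot H_1 .
\]
We have $\partial_I\cT(I,0)=\tau_j'$. By (H1), there is $S_0>0$ such that for $|S|\le S_0$ the map $\theta\mapsto\vartheta$ is a diffeomorphism of $\T$. In this zone $S$ increases along solutions, because $dS/d\tau=\partial_\tau S\,(1+\partial_I\cT\,\partial_\theta H_1)$.

Substituting $d\tau=\partial_I\cT\,dI+\partial_S\cT\,dS$, we obtain the exact identity
\[
\varpi=dI\wedge d(\vartheta\mp\eps^{-1}S^2)-d\mathsf h\wedge dS,\qquad \mathsf h(I,\vartheta,S)=\partial_S\cT\cdot H_1 .
\]
Write $\mathsf h=\bar{\mathsf h}(I,S)+\tilde{\mathsf h}$, where $\tilde{\mathsf h}$ has zero mean in $\vartheta$. Let $\alpha(I,S)=\int_0^S\partial_I\bar{\mathsf h}\,dS'$ and $\xi=\vartheta\mp\eps^{-1}S^2-\alpha$. Then $\varpi=dI\wedge d\xi-d\tilde{\mathsf h}\wedge dS$. So $z=(I,\xi)$ moves, in the time $S$, with the Hamiltonian
\[
\tilde{\mathsf h}\big(I,\ \xi+\alpha(I,S)\pm\eps^{-1}S^2,\ S\big).
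\]
The fast phase no longer depends on $I$. Hence the vector field $\mathsf X(z,S)$ and its flow have bounded derivatives of all orders in $z$.

For $S\le0$ put $Z(z,S)=\int_{-S_0}^S\mathsf X(z,S')\,dS'$. Integrating each Fourier mode by parts where $|S'|\ge\delta$ shows that $Z$ and its $z$-derivatives are $O(\min(\delta,\eps/|S|))$. Along a solution,
\[
z(S)-z(-S_0)=Z(z(S),S)-\int_{-S_0}^S D_zZ\cdot\mathsf X\,dS'=Z(z(S),S)+O(\eps|\log\eps|).
\]
The half $S\ge0$ is treated in the same way, starting from $S_0$. Thus $z$ moves by $O(\delta)$, and the map from $S=-S_0$ to $S=S_0$ is
\[
R_j(z)=z+\int_{-S_0}^{S_0}\mathsf X(z,S)\,dS+O(\eps|\log\eps|).
\]
Since $\mathsf h(I,\vartheta,0)=|2/\omega_j|^{1/2}h_j(I,\vartheta)+O(\eps)$, stationary phase shows that the action component of the integral is $\delta\Delta_j+O(\eps)$. The other component is $O(\delta)$.

\medskip
\noindent\textbf{Between two resonances.}
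Here $\omega\neq0$, and we use the classical one-frequency averaging theorem \cite[Chapter 6]{AKN}. For every $r$ there is a $\tau$-dependent exact symplectic change of variables, smooth in $(I,\theta,\tau,\eps)$, of the form
\[
\bar I=I+\eps\,\frac{H_1-\langle H_1\rangle}{\omega}+O(\eps^2),\qquad \bar\theta=\theta+O(\eps),
\]
after which the Hamiltonian in the time $\tau$ is $\eps^{-1}H_0(\bar I,\tau)+N(\bar I,\tau,\eps)+\eps^rQ$ with smooth $N$ and $Q$. The brackets denote the mean in $\theta$. Let $\partial_\tau\hat N=\partial_IN$, and put
\[
\psi=\bar\theta-\eps^{-1}\Omega_j(\bar I,\tau)-\hat N(\bar I,\tau,\eps).
\]
Then $\varpi=d\bar I\wedge d\psi-\eps^rdQ\wedge d\tau$. In these coordinates each derivative of $Q$ costs at most a factor $\eps^{-1}$. For $r=10$ the motion is therefore the identity up to $O(\eps)$, both in the coordinates $(\bar I,\psi)$ and in the coordinates $(\bar I,\psi+\eps^{-1}\Theta_j(\bar I))$. Fix a section $\tau=\tau_*(\bar I)$ in the middle of the zone. On it, $(\bar I,\psi+\eps^r\tau_*'Q)$ are exactly canonical coordinates.

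\medskip
\noindent\textbf{Matching the zones.}
The function $\Omega_j(I,\cT(I,S))$ does not depend on $I$, so $\partial_I\Omega_j=-\omega\,\partial_I\cT$. On the section $S=S_0$ of the $j$-th resonance this gives
\[
\bar\theta-\eps^{-1}\Omega_j(\bar I,\tau)=\theta+\partial_I\cT\,(H_1-\langle H_1\rangle)\mp\eps^{-1}S_0^2+O(\eps).
\]
Hence $(\bar I,\psi)=(I,\xi+\alpha_j^+(I))+O(\eps)$ there, for a smooth function $\alpha_j^+$. Since $\Omega_j=\Omega_{j+1}+\Theta_j$, the same computation on the section $S=-S_0$ of the next resonance gives
\[
(\bar I,\psi+\eps^{-1}\Theta_j(\bar I))=(I,\xi+\alpha_{j+1}^-(I))+O(\eps).
\]
Factoring through the middle section, we see that the map between these two sections is $P_j'\circ T_j\circ P_j$. Here $T_j$ is the twist with $\Phi_j=\Theta_j+\eps(\alpha_j^+-\alpha_{j+1}^-)$, and $P_j,P_j'$ equal the identity up to $O(\eps)$.

The maps $P_j$, $P_j'$ and $R_j$ are compositions of twists and of holonomies along solutions, written in canonical coordinates. They are exact symplectic. Indeed, holonomies preserve the loop integrals of $I\,d\theta-(\eps^{-1}H_0+H_1)\,d\tau$, and on each of our sections the integral over a circle of constant action equals that action. We set
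\[
K_j=P_j\circ R_j\circ P'_{j-1}.
\]
Then $g_j=\Delta_j+O(\delta|\log\delta|)$ and $f_j=O(1)$ in $C^3$. By (H3) the sequence is admissible.

Finally, fix a multiple $j_0$ of $k$ with $\tau_{j_0-1}>0$ near $\cI$. Let $\Pi$ be the holonomy from $\{\tau=0\}$ to the section $S=-S_0$ of the resonance $j_0$, followed by $(P'_{j_0-1})^{-1}$. It preserves area. It passes through a bounded number of zones, and in each of them the motion has bounded derivatives in coordinates whose own derivatives are polynomial in $1/\eps$. This gives $\beta_0$. The point $z_n$ is attained at the slow time $n/k+O(1)$, and the action changes by $O(\delta)$ in each zone. Hence $I(t)=I_{\lfloor k\eps t\rfloor}+O(\delta)$. \qed

\end{document}
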